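# The Bethe–Sommerfeld conjecture with low regularity and large band overlap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a real potential on $\mathbb R^d$, $d\ge3$, periodic with respect to an arbitrary lattice. We prove that $-\Delta+V$ has finitely many spectral gaps if $V\in L^\infty\cap H^s$ with $s\ge0$ and $s>(d+1)(d-5)/2$. This includes every bounded potential in dimension four. We also show that each large energy $\lambda$ lies in $\gtrsim\lambda^{(d-1)/4}$ bands, which overlap in an interval of length $\gtrsim\lambda^{(3-d)/4}$. There is an arbitrarily small loss in these exponents when $d\equiv1\pmod 4$. Finally, we reduce the smoothness in Veliev's theorem on isoenergetic surfaces from exponential to quadratic in $d$.

## 1. Introduction

Let $\Lambda$ be the period lattice, $\Gamma=\{\gamma:\gamma\cdot\Lambda\subset2\pi\mathbb Z\}$ its dual, and $\mathbb T=\mathbb R^d/\Gamma$. Write $V=\sum_{\theta\in\Gamma}v_\theta e^{i\theta\cdot x}$. The Floquet operators of $-\Delta+V$ act on $\ell^2(\Gamma)$, with standard basis $\mathbf e_\gamma$, by
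$$H(k)=H_0(k)+V,\qquad H_0(k)\mathbf e_\gamma=(k+\gamma)^2\mathbf e_\gamma,\qquad V(\gamma,\gamma')=v_{\gamma-\gamma'} .$$
Their eigenvalues $E_1(k)\le E_2(k)\le\dots$ are continuous on $\mathbb T$. The range of $E_j$ is the $j$th band. Throughout, $\lambda=\rho^2$, and $|S_\rho|$ is the area of the sphere $S_\rho$ of radius $\rho$. Let $m(\lambda)$ be the number of bands containing $\lambda$. Let $\zeta(\lambda)$ be the largest $t$ such that $[\lambda-t,\lambda+t]$ lies in one band.

### Previous results

* Veliev [V, Theorems 4.1 and 5.1] treats all $d\ge2$ and all lattices, for $V\in H^{s_0}$ with
$$s_0=\tfrac{3d-1}2(3^d+d+2)+\tfrac14d3^d+d+6 .$$
He constructs a part of the isoenergetic surface of area at least $(1-C\rho^{-\alpha})|S_\rho|$, where $\alpha=(3^d+d+2)^{-1}$. On it the Bloch functions are within $O(\rho^{-3\alpha})$ of plane waves. Finiteness of the number of gaps follows.
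* Parnovski [P] proved the conjecture for smooth $V$ in all dimensions, with $m(\lambda)\ge1$ and $\zeta(\lambda)\gtrsim\rho^{1-d}$. Parnovski and Sobolev [PS3] extended the conjecture to smooth pseudodifferential perturbations.
* For $d\le4$ the stronger bounds $m\gtrsim\rho^{(d-1)/2}$ and $\zeta\gtrsim\rho^{(3-d)/2}$ are known [DT, S, PS1, PS2]; see also [HM]. The results for $d=4$ assume smoothness. Parnovski [P, §1] remarks that these bounds "do not seem likely to hold in high dimensions".
* For $d\le3$, rough and even singular potentials are allowed [K]. Rational lattices can be treated by arithmetic methods, which give precise multiplicity bounds [S, SS]. For bounded potentials in general dimension the conjecture is recorded as open in [AGQ].

### New results

**Theorem 1.** *Let $d\ge3$, let $\Lambda$ be any lattice, and let $V\in L^\infty\cap H^s(\mathbb R^d/\Lambda)$ be real, where*
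$$s\ge0,\qquad s>\tfrac12(d+1)(d-5).\tag{1}$$
*Let $\nu=0$ if $d\not\equiv1\pmod4$, and let $\nu>0$ be arbitrary otherwise. There is $c>0$ such that, for all large $\lambda$, at least $c\rho^{(d-1)/2-\nu}$ bands contain the whole interval*
$$\big[\lambda-c\rho^{(3-d)/2-\nu},\ \lambda+c\rho^{(3-d)/2-\nu}\big].$$
*In particular, the spectrum has finitely many gaps.*

Thus the low-dimensional overlap bounds hold in every dimension, up to the loss $\nu$. The regularity requirements compare as follows.

| $d$ | 4 | 5 | 6 | 7 |
|---|---|---|---|---|
| $s_0$ in [V] | 569.5 | 2064.75 | 7370 | 25800.25 |
| Theorem 1 | $s=0$ | $s>0$ | $s>3.5$ | $s>8$ |

**Theorem 2.** *Let $d\ge3$ and let $V\in H^{(d+1)^2}$ be real. Put $\varepsilon=\rho^{-1/(d+1)}$. There is $C$ such that, for all large $\rho$, the surface $\{k\in\mathbb T:\rho^2\in\operatorname{spec}H(k)\}$ has a subset of area at least $(1-C\varepsilon)|S_\rho|$ with the following property. At each of its points the surface is smooth, the eigenvalue $\rho^2$ is simple, and a unit eigenvector lies within $C\varepsilon$ of some $\mathbf e_\gamma$.*

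We do not settle the conjecture for all bounded potentials when $d\ge5$, and we do not claim that (1) is optimal.

Theorem 1 follows from an asymptotic formula. Put
$$N(\lambda,k)=\#\{j:E_j(k)<\lambda\}+\tfrac12\#\{j:E_j(k)=\lambda\},\qquad N_\ell(\lambda)=\int_{\mathbb T}e^{i\ell\cdot k}N(\lambda,k)\,dk\quad(\ell\in\Lambda).$$

**Theorem 3.** *Assume the hypotheses of Theorem 1 and $v_0=0$. There is $\kappa>0$ such that, uniformly for $0<|\ell|\le\rho^{1/8}$ and $0\le t\le1$,*
$$N_\ell(\lambda)=(2\pi\rho/|\ell|)^{d/2}J_{d/2}(\rho|\ell|)+O(\rho^{(d-1)/2-\kappa}),$$
$$N_0(\lambda+t)-N_0(\lambda-t)\lesssim t\rho^{d-2}+\rho^{(d-1)/2-\kappa}.$$

**Method and credits.** To prove Theorem 3 we compute no individual eigenvalue. We compare $H(k)$ with its compressions to boundedly many balls of radius $\rho/2$, each of which is monotone in one direction of $k$. The error is controlled by the Hilbert–Schmidt norm of a commutator.

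The use of the coefficients $N_\ell$ follows [DT, HM, PS1]. Monotonicity of resonant blocks is used in [P, PSh]; the papers [PSh] expand the density of states and the spectral function for smooth potentials. Cluster decompositions near a sphere appear in Bourgain's work [B]. Our cluster bound adapts Lochak's proof of Nekhoroshev's theorem [Lo]. We also use the classical ideas of spectral averaging and Pleijel's Tauberian inequality. Theorem 2 follows the exclusion scheme of [V, P].

## 2. Preliminaries

Subtracting a constant, we assume $v_0=0$. The number $\rho$ is large, and constants may depend on $d,\Lambda,V,s$. The norms $\|\cdot\|,\|\cdot\|_2,\|\cdot\|_1$ of operators are the operator, Hilbert–Schmidt and trace norms. We write $\langle x\rangle=1+|x|$.

In proving Theorems 1 and 3 for $d\le5$ we may assume $s\le1/2$. For $d\ge6$, condition (1) implies
$$s>d-3\ge d/2,\qquad s\ge3+s/(d+1).\tag2$$
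Put $K=12(d+\sum|v_\theta|)$ if $s>d/2$, and $K=12(d+\|V\|_\infty)$ otherwise. Set
$$\varepsilon=\rho^{-1/(d+1)},\qquad R=c_0/\varepsilon,\qquad \Sigma=\{\xi:\big||\xi|^2-\lambda\big|\le2K\},\qquad\Sigma_\theta=\Sigma\cap(\Sigma-\theta),$$
where $c_0>0$ is a small constant chosen in Lemma 4.

### 2.1. Geometry of the shell

For $\theta\in\Gamma\setminus\{0\}$ write $\xi=t\theta/|\theta|+r\sigma$, where $\sigma$ is a unit vector orthogonal to $\theta$. In the variables $E=|\xi|^2$ and $E'=|\xi+\theta|^2$,
$$d\xi=\frac{r^{d-3}}{4|\theta|}\,dE\,dE'\,d\sigma,\qquad r^2\le\min(E,E').\tag3$$
Consequently
$$|\Sigma_\theta|\lesssim\frac{\rho^{d-3}}{|\theta|},\qquad
\int_{|\xi|\le2\rho}\frac{d\xi}{\langle|\xi|^2-\lambda\rangle^{2}\langle|\xi+\theta|^2-\lambda\rangle}\lesssim\frac{\rho^{d-3}\log(\rho+|\theta|)}{|\theta|}.\tag4$$

Join two points of $\Sigma$ if their difference is in $\Gamma$ and has length at most $R$. Let $L(\xi)$ be the diameter of the connected component of $\xi$.

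**Lemma 4.** *If $c_0$ is small enough, then $L\lesssim\rho\varepsilon$, and*
$$\int_{\Sigma_\theta}\big(|\theta|^2+L(\xi)^2+L(\xi+\theta)^2\big)\,d\xi\lesssim\rho^{d-2}\log\rho\qquad(|\theta|>R).$$

*Proof.* Fix $\xi\in\Sigma$. Minkowski's theorem gives $n\in\Lambda\setminus\{0\}$ with $|n|\le C\varepsilon^{1-d}$ and $\operatorname{dist}(n,\mathbb R\xi)\le\varepsilon$. Put $r_n=\rho\varepsilon/|n|$, so that $\varepsilon^{-1}\lesssim r_n\lesssim\rho\varepsilon$. If $\pi_n$ is the orthogonal projection onto $n^\perp$, then $|\pi_n\xi|\le2r_n$.

Suppose that $\xi'\in\Sigma$ and $n\cdot\xi'=n\cdot\xi$. Then $|\pi_n\xi'|^2\le|\pi_n\xi|^2+4K$. Hence $|\pi_n\xi'|\le3r_n$, and the component of $\xi'$ along $n$ has length at least $\rho/2$. If $\xi'$ is joined to $\xi'+\gamma$, then $|\xi'\cdot\gamma|\le R^2$. Therefore
$$|n\cdot\gamma|\le\frac{2|n|}\rho\,(R^2+3r_nR)\le2Cc_0^2+6c_0<2\pi$$
for small $c_0$. This forces $n\cdot\gamma=0$. By induction, $n\cdot\xi'$ is constant on the component of $\xi$. Thus $L(\xi)\le6r_n\lesssim\rho\varepsilon$. Note also that $\xi$ is within $5r_n$ of one of the points $\pm\rho n/|n|$.

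The set $\Sigma_\theta$ is empty for $|\theta|>3\rho$. So (4) handles the term $|\theta|^2$, and it handles all terms if $|\theta|\ge\rho$.

Let $R<|\theta|\le\rho$. In the coordinates (3), $\Sigma_\theta$ is a union of $(d-2)$-spheres of radius at least $\rho/2$. A ball of radius $5r_n$ covers a fraction $O((\varepsilon/|n|)^{d-2})$ of each. Hence
$$\int_{\Sigma_\theta}L^2\,d\xi\lesssim\frac{\rho^{d-3}}{R}\sum_{0<|n|\le C\varepsilon^{1-d}}\rho^2\Big(\frac\varepsilon{|n|}\Big)^d\lesssim\rho^{d-1}\varepsilon^{d+1}\log\rho=\rho^{d-2}\log\rho .$$
The term $L(\xi+\theta)^2$ follows on replacing $\theta$ by $-\theta$. ∎

### 2.2. Cells

We divide fixed bounded regions of $k$-space into disjoint *cells* $q$ of volume $\asymp\rho^{-d}$ and diameter at most $\sqrt d/\rho$. For a cell with centre $k_q$, put
$$q^*=\{k\in\mathbb C^d:|k-k_q|\le d/\rho\},\qquad D(\gamma)=|k_q+\gamma|^2-\lambda,$$
$$w(\gamma)=(K+|D(\gamma)|)^{-1/2},\qquad S=\{\gamma:|D(\gamma)|\le K\},\qquad P=1_S .$$
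Functions on $\Gamma$ are identified with diagonal operators. Since $|k_q+\gamma|\le\rho+|D(\gamma)|/(2\rho)$,
$$|(k+\gamma)^2-\lambda-D(\gamma)|\le\tfrac14\big(K+|D(\gamma)|\big)\qquad(k\in q^*).\tag5$$
For $k\in q$ this gives $k+S\subset\Sigma$ and $w(\gamma)^{-2}\asymp\langle|k+\gamma|^2-\lambda\rangle$. We pass from sums over cells to integrals by
$$\sum_q\int_q\sum_\gamma\Phi(k+\gamma)\,dk\lesssim\int_{\mathbb R^d}\Phi\qquad(\Phi\ge0).\tag6$$
For example, $\sum_q|q|\,|S|\lesssim\rho^{d-2}$.

A *cluster* is a connected component of $S$ under steps of length at most $R$. The cluster of $\gamma$ has diameter at most $L(k+\gamma)$ for every $k\in q$.

### 2.3. Schur complements and domination

For $X\subset\Gamma$ let $H_X$ be the compression of $H(k)$ to $\ell^2(X)$. Let $G_X=(H_X-z)^{-1}$, extended by zero. Write $G=G_\Gamma$ and $G^0=(H_0-z)^{-1}$. If $X'\subset X$, $\Pi=1_{X\setminus X'}$, and both resolvents exist, block inversion gives
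$$G_X=G_{X'}+(1-G_{X'}V)\,\Pi G_X\Pi\,(1-VG_{X'}).\tag7$$
Moreover, $\Pi G_X\Pi$ is the inverse of $\Pi(H-z-VG_{X'}V)\Pi$ on the range of $\Pi$.

In the rest of this subsection let $s>d/2$. Then $\ell^2_s=\{u:\langle\cdot\rangle^su\in\ell^2(\Gamma)\}$ is a convolution algebra contained in $\ell^1$. We use two terms for families of matrices $Z$ satisfying $|Z(\gamma,\gamma')|\le u(\gamma-\gamma')$:

* $Z$ is *dominated* if $u\in\ell^2_s$ can be chosen independently of all parameters.
* $Z$ is *remote* if $u$ can be chosen with $\|u\|_{\ell^2}\lesssim\rho^{-s}$.

Dominated matrices are uniformly bounded and form an algebra. By Young's inequality, the product of a remote and a dominated matrix is remote. If $Z$ is dominated and $\operatorname{dist}(X_1,X_2)\gtrsim\rho$, then $1_{X_1}Z1_{X_2}$ is remote. A remote matrix on $\ell^2(S)$ satisfies
$$\|Z\|_2\lesssim|S|^{1/2}\rho^{-s},\qquad\|Z\|_1\lesssim|S|\rho^{-s}.\tag8$$

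Let $\operatorname{Re}z=\lambda$ and $k\in q^*$. For $\gamma\notin S$, (5) gives $|(k+\gamma)^2-z|\ge|D(\gamma)|/2$. So for $X\subset\Gamma\setminus S$ the Neumann series for $G_X$ converges and is holomorphic in $k$. It shows that $w^{-2}G_X$, and hence $G_X$, is dominated by $4\sum_{n\ge0}(2/K)^n|v|^{*n}$. This sequence is in $\ell^2_s$, because $\||v|^{*n}\|_{\ell^2_s}\le n^{s+1}\|v\|_{\ell^1}^{n-1}\|v\|_{\ell^2_s}$. We put
$$Q=G_{\Gamma\setminus S},\qquad T=P(V-VQV)P,\qquad F=(H_0-z)P+T.\tag9$$

## 3. Monotone blocks

In Sections 3–5 we use the parameters
$$\beta=\frac s{d+1}-\frac{d-5}2>0,\qquad\kappa=\frac{\min(\beta,1)}8,\qquad Y\in[\tfrac12\rho^\kappa,2\rho^\kappa],\qquad\eta=\rho^{-1}\varepsilon^s .$$
Thus $\rho^{d-2}\eta=\rho^{(d-1)/2-\beta}$ and $\log\rho\lesssim Y$.

Fix $0\le\psi\in C_c^\infty(\mathbb R^d)$ with $\sum_\gamma\psi(k+\gamma)=1$. Integrating a periodic function over $\mathbb T$ is the same as integrating it against $\psi$.

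Partition $\{\gamma\in\Gamma:\big||\gamma|-\rho\big|\le\rho/10\}$ into boundedly many sets $A$, each within distance $\rho/5$ of a point $\rho\omega$ with $|\omega|=1$. Fix one such $A$ and put
$$B=\{\gamma\in\Gamma:|\gamma-\rho\omega|\le\rho/2\}.$$
Cover $\operatorname{supp}\psi$ by cubical cells of side $1/\rho$ with one edge parallel to $\omega$.

**Lemma 5.** *(a) Let $n\ge1$, let $k$ be real and bounded, and let $\chi$ be smooth and supported in a fixed interval. Uniformly in non-real $z$,*
$$\Big\|\int\chi(t)\,G_B(z,k+t\omega)^n\,dt\Big\|\lesssim_n\rho^{-n}\|\chi\|_{C^{n+1}}.$$

*(b) Let $z=\lambda+iy$ with $0<y\le2Y$. If the matrix $Z(k)$ is holomorphic on $q^*$, then*
$$\int_q\|ZG_B\|_2^2\,dk\lesssim\frac{|q|}y\sup_{q^*}\|Z\|_2^2 .$$

*(c) For the same $z$ and constant $Z$,*
$$\int_q\|ZG_B\|_2^2\,dk\lesssim\frac{|q|Y^2}y\|Z1_Bw^2\|_2^2 .$$

*Parts (b) and (c) also hold with the factors in reverse order.*

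*Proof.* (a) Suppose $\operatorname{Im}z<0$; the other case follows by taking adjoints. Let $U(\varsigma)=G_B(z,k+\varsigma\omega)^n$. For $\gamma\in B$, bounded real $t$ and $0\le\tau\le1$,
$$\operatorname{Im}\,(k+(t+i\tau)\omega+\gamma)^2\ge\tau\rho/2 .$$
So $U$ is holomorphic there, and $\|U(t+i\tau)\|\le(2/\rho\tau)^n$. Put $\chi_\tau=\sum_{j\le n}\chi^{(j)}(i\tau)^j/j!$, as in [H, Theorem 3.1.11]. Integration by parts gives
$$\frac d{d\tau}\int\chi_\tau(t)U(t+i\tau)\,dt=-i\frac{(i\tau)^n}{n!}\int\chi^{(n+1)}(t)U(t+i\tau)\,dt .$$
Integrating over $0\le\tau\le1$ proves (a).

(b) For real $k$ we have $yG_BG_B^*=yG_B^*G_B=\operatorname{Im}G_B$. So (a), with $n=1$ and $\chi\ge0$, gives
$$\int_{-1}^1\|Z_0G_B(z,k+t\omega)\|_2^2\,dt\lesssim(\rho y)^{-1}\|Z_0\|_2^2$$
for every constant $Z_0$. Take $k$ in the middle cross-section of $q$ and $|t|\le1/(2\rho)$. Cauchy's formula writes $Z(k+t\omega)$ as the mean of $Z(k+\varsigma\omega)\,\varsigma/(\varsigma-t)$ over $|\varsigma|=1/\rho$, and $|\varsigma/(\varsigma-t)|\le2$. Apply the last estimate for each $\varsigma$, and integrate over the cross-section, whose area is $\rho|q|$.

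(c) Let $z_0=\lambda+iK$. By (5), $|(k+\gamma)^2-z_0|\ge w(\gamma)^{-2}/4$ on $q^*$. By the Neumann series, $G_B(z_0)$ is holomorphic on $q^*$ and $\|w^{-2}G_B(z_0)\|\le8$. Now write
$$ZG_B(z)=ZG_B(z_0)+(z-z_0)\,ZG_B(z_0)\,G_B(z)$$
and apply (b) to $ZG_B(z_0)$.

The reversed versions have the same proofs. ∎

## 4. Comparison with a monotone block

**Proposition 6.** *Let $\Delta(y,k)=\operatorname{tr}1_A(G-G_B)$ at $z=\lambda+iy$. For $\eta\le y\le2Y$,*
$$\int\psi(k)\,|\Delta(y,k)|\,dk\lesssim Y^5\rho^{d-2}\,\eta/y .$$

*Proof.* We use an algebraic identity. Suppose $g=F^{-1}$ and $\phi F_Bg_B=g_BF_B\phi=\phi$. Put $C_1=F\phi-\phi F_B$ and $C_2=\phi F-F_B\phi$. Then $g\phi=\phi g_B-gC_1g_B$ and $\phi g=g_B\phi-g_BC_2g$. Hence
$$\phi g\phi-\phi^2g_B=-g_B\phi C_1g_B+g_BC_2\,g\,C_1g_B .\tag{10}$$

Fix $\phi_0:\mathbb R^d\to[0,1]$ with Lipschitz constant $O(1/\rho)$. We take it equal to $1$ within distance $0.3\rho$ of $\rho\omega$, and equal to $0$ beyond distance $0.4\rho$.

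**Case $d\le5$.** Apply (10) with $F=F_B=H-z$, $g=G$, $g_B=G_B$ and $\phi=\phi_0$. Then $C_1=-C_2=[V,\phi_0]$. Since $\phi_0=1$ on $A$, on each cell we get
$$|\Delta|\le\|G_Bw^{-1}\|_2\,\|wC_1G_B\|_2+\|G_BC_1w\|_2\,\|w^{-1}Gw^{-1}\|\,\|wC_1G_B\|_2 .$$

Let $G_1=G^0(z_0)$ and $W=V+z_0-z$. Then $G=G_1-G_1WG_1+G_1WGWG_1$, so $\|w^{-1}Gw^{-1}\|\lesssim Y^2/y$.

Next, (6) gives $\sum_q|q|\,\|1_Bw\|_2^2\lesssim\rho^{d-2}\log\rho$. By (4), (6) and $s\le1/2$,
$$\sum_q|q|\,\|wC_11_Bw^2\|_2^2\lesssim\sum_{\theta\ne0}|v_\theta|^2\min\Big(1,\frac{|\theta|^2}{\rho^2}\Big)\frac{\rho^{d-3}\log(\rho+|\theta|)}{|\theta|}\lesssim\rho^{d-4-2s}\log\rho .$$
The last quantity is at most $\rho^{d-2}\eta^2\log\rho$. Lemma 5(c) and the Cauchy–Schwarz inequality now give
$$\int\psi|\Delta|\,dk\lesssim Y^5\rho^{d-2}(\eta/y+\eta^2/y^2).$$
This suffices, because $y\ge\eta$.

**Case $d\ge6$.** Work on one cell, with $Q,T,F$ as in (9). Define $T_B$ and $F_B$ by the same formulas with $Q_B=G_{B\setminus S}$ in place of $Q$. Put
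$$g=PGP,\qquad g_B=PG_BP,\qquad M=P(1-VQ)1_A(1-QV)P,$$
and define $M_B$ using $Q_B$. By (7),
$$\Delta=\operatorname{tr}1_A(Q-Q_B)+\operatorname{tr}gM-\operatorname{tr}g_BM_B .$$

For $\gamma\in S$, let $\phi(\gamma)$ be the minimum of $\phi_0$ over the cluster of $\gamma$. Set $\phi=0$ off $S$. Clusters have diameter $o(\rho)$ by Lemma 4. So the support of $P-\phi$ is at distance $\gtrsim\rho$ from $A$. Both $A$ and $\operatorname{supp}\phi$ are at distance $\gtrsim\rho$ from $B^c$. Another application of (7) gives
$$Q-Q_B=(1-Q_BV)\,1_{B^c}Q1_{B^c}\,(1-VQ_B).$$
By §2.3, the following matrices are therefore remote, uniformly on $q^*$:
$$1_A(Q-Q_B),\quad M-M_B,\quad(P-\phi)M,\quad M(P-\phi),\quad\phi(T-T_B),\quad(T-T_B)\phi .$$
In particular, $M-\phi M\phi$ and $M_B-M\phi^2$ are remote. Since $\|g\|,\|g_B\|\le1/y$, estimate (8) gives
$$\Delta=\operatorname{tr}\big[(\phi g\phi-\phi^2g_B)M\big]+O\big(\rho^{d-s}+|S|\rho^{-s}/y\big).$$
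The hypotheses of (10) hold, because $\phi$ is supported in $S\cap B$. Also $\rho^{-s}\le\rho^{-2}\eta$ by (2). Thus
$$|\Delta|\lesssim\|g_B\|_2\|C_1g_B\|_2+y^{-1}\|g_BC_2\|_2\|C_1g_B\|_2+\rho^{d-2}\eta+|S|\eta/y .\tag{11}$$

The matrices $C_1$ and $-C_2$ are holomorphic on $q^*$ and differ from $[T,\phi]$ by remote matrices. Let $u$ dominate $T$. The entry of $[T,\phi]$ at $(\gamma+\theta,\gamma)$ vanishes unless both points are in $S$ and $|\theta|>R$. In that case, for every $k\in q$, its supremum over $q^*$ is
$$\lesssim u(\theta)\,\rho^{-1}\big(|\theta|+L(k+\gamma)+L(k+\gamma+\theta)\big).$$
Lemma 4, (6) and (8) give, for $i=1,2$,
$$\sum_q|q|\sup_{q^*}\|C_i\|_2^2\lesssim\rho^{d-4}\log\rho\sum_{|\theta|>R}u(\theta)^2+\rho^{d-2-2s}\lesssim\rho^{d-2}\eta^2\log\rho .$$
Apply Lemma 5(b) with $Z=P$, $C_1$ and $C_2$. By Cauchy–Schwarz, the integral of (11) over all cells is $\lesssim Y\rho^{d-2}(\eta/y+\eta^2/y^2)$. ∎

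## 5. Proof of Theorem 3

### 5.1. Splitting the step function

Let $p=4d$. Choose a real function $a$ that equals $1$ on $[0,1]$, is a polynomial on $(1,2]$, vanishes on $(2,\infty)$, and satisfies $\int_0^\infty y^ja(y)\,dy=0$ for $0\le j<p$. With $x=E-\lambda$, define
$$f(E)=-\frac1\pi\int_0^{2Y}\frac{a(y/Y)\,x}{x^2+y^2}\,dy,\qquad h(E)=\frac12-\frac1\pi\int_Y^\infty\frac{(1-a(y/Y))\,x}{x^2+y^2}\,dy .$$
Then $f+h$ equals $1$, $\frac12$, $0$ for $E<\lambda$, $E=\lambda$, $E>\lambda$ respectively. Thus $N(\lambda,k)=\operatorname{tr}f(H(k))+\operatorname{tr}h(H(k))$.

Expansion in powers of $y/x$ gives $f=O((Y/|x|)^p)$ for complex $x$ with $|x|\ge3Y$. The function $h$ is holomorphic for $|\operatorname{Im}x|<Y$, and it is uniformly bounded for $|\operatorname{Im}x|\le Y/2$, $|x|\le5Y$. Cauchy's estimates give, for real $E$ and $n\ge1$,
$$|f(E)|\le C\langle x/Y\rangle^{-p},\qquad|h^{(n)}(E)|\le Cn!\,(2/Y)^n\langle x/Y\rangle^{-p},\tag{12}$$
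with $C$ independent of $n$. Since $V$ moves each eigenvalue by at most $\|V\|_\infty$,
$$\int_{\mathbb T}\sum_j\Big\langle\frac{E_j(k)-\lambda}Y\Big\rangle^{-d}dk\lesssim Y\rho^{d-2}.\tag{13}$$

### 5.2. The term $f$

We claim that for all $|\ell|\le\rho^{1/8}$, including $\ell=0$,
$$\Big|\int\psi\,e^{i\ell\cdot k}\operatorname{tr}f(H(k))\,dk\Big|\lesssim Y^6\rho^{d-2}\eta+Y\lesssim\rho^{(d-1)/2-\kappa}.\tag{14}$$

*Step 1: frequencies far from the sphere.* Let $\Pi_b$ be the indicator of $\big||\gamma|-\rho\big|>b\rho$, for fixed $b>0$. Let $\varphi$ be a unit eigenvector whose eigenvalue is within $\rho$ of $\lambda$. The eigenvalue equation gives
$$\|\Pi_b\varphi\|\lesssim\rho^{-2}\|\Pi_bV\varphi\|\lesssim\rho^{-2}.$$
If $d\ge6$, then $\sum_{|\theta|\ge b\rho/2}|v_\theta|\lesssim\rho^{d/2-s}$, so
$$\|\Pi_b\varphi\|\lesssim\rho^{-2}\|\Pi_{b/2}\varphi\|+\rho^{d/2-s-2}.$$
Iterate this $d$ times and use $s>d-3$. In every dimension we obtain $\|\Pi_{1/10}\varphi\|^2\lesssim\rho^{2-d}$.

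All other eigenvalues satisfy $|f(E_j)|\lesssim(Y/\rho)^{3d}\langle(E_j-\lambda)/Y\rangle^{-d}$. So (12) and (13) give $\int\psi\,|\operatorname{tr}\Pi_{1/10}f(H)|\,dk\lesssim Y$. It remains to estimate $\operatorname{tr}1_Af(H)$ for each $A$.

*Step 2: replacing $H$ by $H_B$.* We use Pleijel's elementary inequality
$$\Big|\int_0^\eta\frac{x\,dy}{x^2+y^2}-\frac{\eta x}{x^2+\eta^2}\Big|\lesssim\frac{\eta^2}{x^2+\eta^2}.$$
It holds because the integral is $\arctan(\eta/x)$ for $x\neq0$. Applying it to the spectral measures of $H$ and $H_B$ gives
$$|\operatorname{tr}1_A(f(H)-f(H_B))|\lesssim\int_\eta^{2Y}|\Delta(y,k)|\,dy+\eta|\Delta(\eta,k)|+\eta^2\|G_B(\lambda+i\eta)\|_2^2 .$$
Use Proposition 6 for the first two terms. For the third, use Lemma 5(c) and $\sum_q|q|\,\|1_Bw^2\|_2^2\lesssim\rho^{d-2}$. The integral against $\psi$ is $\lesssim Y^6\rho^{d-2}\eta$.

*Step 3: the block.* Put $\mathcal G(z)=\int\psi\,e^{i\ell\cdot k}G_B(z,k)\,dk$. Then
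$$\int\psi\,e^{i\ell\cdot k}f(H_B)\,dk=-\frac1{2\pi}\sum_\pm\int_0^{2Y}a(y/Y)\,\mathcal G(\lambda\pm iy)\,dy .$$
Lemma 5(a) gives $\|\mathcal G^{(p)}(z)\|\lesssim\rho^{-p-1}\langle\ell\rangle^{p+2}$. Expand $\mathcal G(\lambda\pm iy)$ by Taylor's formula at $y=Y$. The polynomial of degree $p-1$ integrates to zero against $a(y/Y)$. So the operator above has norm
$$\lesssim(Y/\rho)^{p+1}\langle\ell\rangle^{p+2}\lesssim\rho^{-3d}.$$
Its trace against $1_A$ is $O(1)$. This proves (14).

### 5.3. The term $h$

We claim that for $\ell\ne0$,
$$\Big|\int_{\mathbb T}e^{i\ell\cdot k}\operatorname{tr}\big(h(H)-h(H_0)\big)\,dk\Big|\lesssim\rho^{(d-1)/2-\kappa}.\tag{15}$$
The Neumann series at $z=\lambda+iy$ gives $h(H)-h(H_0)=\sum_{n\ge1}h_n$, where
$$h_n=-\frac{(-1)^n}{2\pi}\int_{|y|\ge Y}\big(1-a(|y|/Y)\big)\,G^0(VG^0)^n\,dy .$$
We use the identity
$$\prod_{i=0}^n(b_i-z)^{-1}=n!\int\Big(\sum_it_ib_i-z\Big)^{-n-1}dt\qquad(b_i\in\mathbb R),$$
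where $t$ ranges over the simplex $t_i\ge0$, $\sum t_i=1$, of total mass $1/n!$. With $\xi=k+\gamma$, it yields
$$h_n(\gamma,\gamma)=\sum_{\substack{\gamma_1,\dots,\gamma_{n-1}\\ \gamma_0=\gamma_n=0}}\ \prod_{i=1}^nv_{\gamma_{i-1}-\gamma_i}\int h^{(n)}\Big(\sum_it_i|\xi+\gamma_i|^2\Big)dt .$$
The argument of $h^{(n)}$ is $|\xi+\bar\gamma|^2+b$, where $\bar\gamma=\sum t_i\gamma_i$ and $b\ge0$ do not depend on $\xi$.

By (12), the $L^1(d\xi)$ norm of $h^{(n)}(|\xi+\bar\gamma|^2+b)$ is $\lesssim n!(2/Y)^nY\rho^{d-2}$. This justifies the interchanges of sums and integrals below. The Fourier transform of the unit sphere is $O(|\cdot|^{-(d-1)/2})$, so
$$\Big|\int e^{i\ell\cdot\xi}h^{(n)}(|\xi+\bar\gamma|^2+b)\,d\xi\Big|\lesssim\int_0^\infty|h^{(n)}(E+b)|E^{(d-3)/4}dE\lesssim n!\Big(\frac2Y\Big)^nY\rho^{(d-3)/2}.$$
Hence $h_n$ contributes at most $Cc_n(2/Y)^nY\rho^{(d-3)/2}$ to (15), where $c_n=|v|^{*n}(0)$.

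If $d\ge6$, then $c_n\le\|v\|_{\ell^1}^n$. The total is $O(\rho^{(d-3)/2})$, which proves (15).

If $d\le5$, use this bound only for $n=1,2$, where $c_1=0$ and $c_2=\sum|v_\theta|^2$. The remainder of the Neumann series is $-G^0VG^0VGVG^0$. Since $G=(1-GV)G^0$, its trace norm is $\lesssim\|G^0VG^0\|_2^2$. Moreover,
$$\int_{\mathbb T}\|G^0VG^0\|_2^2\,dk=\sum_{\theta\ne0}|v_\theta|^2\int\frac{d\xi}{\big||\xi|^2-z\big|^2\,\big||\xi+\theta|^2-z\big|^2}.$$
For $Y\le|y|\le\lambda$ this is $O(\rho^{d-3}y^{-2})$, by (3) and $r^{d-3}\le(EE')^{(d-3)/4}$. For $|y|\ge\lambda$ it is $O(|y|^{d/2-4})$, by Cauchy–Schwarz. Integration in $y$ gives $O(\rho^{d-3}/Y+1)$. Since $d-3\le(d-1)/2$, this proves (15).

### 5.4. Conclusion

Estimate (14) holds for $V=0$ as well. Together with (15), it shows that for $0<|\ell|\le\rho^{1/8}$ the coefficient $N_\ell(\lambda)$ is within $O(\rho^{(d-1)/2-\kappa})$ of its free value
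$$\int_{|\xi|<\rho}e^{i\ell\cdot\xi}d\xi=(2\pi\rho/|\ell|)^{d/2}J_{d/2}(\rho|\ell|).$$

For the second assertion, apply (14) with $\ell=0$ at the energies $\lambda\pm t$, using the same $Y$. For fixed $Y$, the derivative of $\int_{\mathbb T}\operatorname{tr}h(H)\,dk$ with respect to $\lambda$ is $O(\rho^{d-2})$, by (12) and (13). ∎

## 6. Proof of Theorem 1

We may assume $\nu<\kappa$. We first show that for every large $\rho$ there is $\ell\ne0$ with
$$|N_\ell(\rho^2)|\gtrsim\sigma:=\rho^{(d-1)/2-\nu}.\tag{16}$$
For the free operator such bounds are known [DT, PS1]; we include the argument. The main term in Theorem 3 equals
$$c_d\,\rho^{(d-1)/2}|\ell|^{-(d+1)/2}\big(\cos(\rho|\ell|-\vartheta)+O(1/\rho)\big),\qquad\vartheta=(d+1)\pi/4 .$$

If $d\not\equiv1\pmod4$, the periodic functions $\cos(x-\vartheta)$ and $\cos(2x-\vartheta)$ have no common zero. So, for any fixed $\ell_0\ne0$, (16) holds with $\ell=\ell_0$ or $\ell=2\ell_0$.

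If $d\equiv1\pmod4$, the cosine is $\pm\sin(\rho|\ell|)$. Fix independent $\ell_0,\ell_1\in\Lambda$ and put $b(t)=|\ell_0+t\ell_1|$. For large $t$, $b$ has a convergent Laurent expansion with nonzero coefficient of $t^{-1}$. So for $j\ge2$ its $j$th finite difference at an integer $n$ is asymptotic to $\pm C_jn^{-j-1}$, with $C_j>0$.

Choose $n=\lfloor(2C_j\rho/\pi)^{1/(j+1)}\rfloor$. The $j$th difference of $\rho b$ at $n$ is then $\pm\pi/2+o(1)$. Hence one of $\rho b(n),\dots,\rho b(n+j)$ is at distance at least $2^{-j}$ from $\pi\mathbb Z$. The corresponding $\ell$ has length $O(\rho^{1/(j+1)})$. Taking $j$ large proves (16).

Let $\bar N=N_0/|\mathbb T|$ be the mean of $N$. For $\ell\ne0$,
$$|N_\ell|\le\int_{\mathbb T}|N-\bar N|\,dk=2\int_{\mathbb T}(N-\bar N)_+\,dk\le2|\mathbb T|\,\big(\max_kN-\bar N\big).$$
Put $t=c'\sigma\rho^{2-d}$ with $c'\le1$. By (16) at the energy $\lambda-t$, there is $k_1$ with $N(\lambda-t,k_1)\ge\bar N(\lambda-t)+2c\sigma$, where $c>0$ is independent of $c'$. For small $c'$, Theorem 3 gives $\bar N(\lambda+t)\le\bar N(\lambda-t)+c\sigma$. Choose $k_2$ with $N(\lambda+t,k_2)\le\bar N(\lambda+t)$.

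There are then at least $c\sigma-1$ integers $j$ with $N(\lambda+t,k_2)<j\le N(\lambda-t,k_1)$. Each satisfies $E_j(k_1)\le\lambda-t$ and $E_j(k_2)\ge\lambda+t$. By continuity, the $j$th band contains $[\lambda-t,\lambda+t]$. ∎

## 7. Proof of Theorem 2

Now $s=(d+1)^2$. Partition a fundamental parallelepiped of $\Gamma$ into cells, and write $q'=q^*\cap\mathbb R^d$. Use (9) with $z=\lambda$. For $k\in q'$ the matrix $F(k)$ is Hermitian, and $x\mapsto(1-QV)x$ is a bijection from $\ker F(k)$ onto $\ker(H(k)-\lambda)$.

Let $u$ dominate both $T$ and $w^{-2}QV$. Let $F^\circ$ be the block-diagonal part of $F$ with respect to the clusters, and put $\delta=\varepsilon\rho^{-d}$. Then
$$\|F-F^\circ\|\le\sum_{|\theta|>R}u(\theta)\lesssim R^{d/2-s}\lesssim\varepsilon\delta.\tag{17}$$

**Step 1: all blocks are monotone.** For a unit vector $\omega$ we have $\partial_\omega T=PVQ(\partial_\omega H_0)QVP$. Off $S$, the diagonal matrix $|\partial_\omega H_0||G^0|^2$ is at most $16\rho/K^2$. The Neumann series for $Q$ therefore gives
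$$\|\partial_\omega T\|\le64\rho\|V\|^2/K^2\le\rho/2 .$$
A cluster has diameter $o(\rho)$. If $\omega$ is the direction of one of its points, the corresponding block of $\partial_\omega F^\circ$ is thus at least $\rho$ on $q'$. So each ordered eigenvalue of the block is $O(\delta)$ only on a subset of $q'$ of volume $O(\delta|q|)$.

**Step 2: good sites.** Call $\gamma\in S$ *good* if

1. $\{\gamma\}$ is a cluster;
2. $|2k_q+\gamma+\gamma'|>1$ for all $\gamma'\in S$;
3. $\sum_{\theta\ne0}u(\theta)w(\gamma+\theta)^2\le\rho^{-2/3}$.

We claim that
$$\sum_q|q|\,\#\{\gamma\in S\text{ not good}\}\lesssim\varepsilon\rho^{d-2}.\tag{18}$$
By (4) and (6), failure of condition 1 contributes $\lesssim\rho^{d-3}R^{d-1}\lesssim\varepsilon^2\rho^{d-2}$. By (4) and Markov's inequality, failure of condition 3 contributes $\lesssim\rho^{d-3+2/3}\log\rho\lesssim\varepsilon\rho^{d-2}$.

If condition 2 fails, then each $\xi\in q+\gamma$ lies in some $\Sigma_\theta$ with $|2\xi+\theta|\le2$. The parallelogram law gives $|\theta|^2=4\lambda+O(1)$. Landau's theorem [La] states that
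$$\#\{\theta\in\Gamma:|\theta|\le r\}=c_\Gamma r^d+O(r^{d-2+2/(d+1)}).$$
So there are $O(\rho^{d-2}\varepsilon^{-2})$ such $\theta$. Each accounts for volume $O(1/\rho)$, giving $O(\varepsilon^{d-1}\rho^{d-2})$ in total. This proves (18).

For good $\gamma$ put $\mu_\gamma(k)=F(\gamma,\gamma)$. The entry of $QV\mathbf e_\gamma$ at $\gamma+\theta$ vanishes for $\theta=0$ and is at most $u(\theta)w(\gamma+\theta)^2$ in modulus otherwise. Condition 3, $v_0=0$ and the formula for $\partial_\omega T$ give, on $q'$,
$$\|QV\mathbf e_\gamma\|\le\rho^{-2/3},\quad\mu_\gamma=|k+\gamma|^2-\lambda+O(\rho^{-2/3}),\quad\nabla\mu_\gamma=2(k_q+\gamma)+O(\rho^{-1/3}).\tag{19}$$

**Step 3: pairs of good sites.** Let $\gamma\ne\gamma'$ be good. Put $b_+=2k_q+\gamma+\gamma'$ and $b_-=\gamma-\gamma'$. Then $|b_\pm|\gtrsim1$, $|b_+||b_-|\gtrsim\rho$ and $b_+\cdot b_-=O(1)$.

By (19), the gradients of $(\mu_\gamma\pm\mu_{\gamma'})/(2|b_\pm|)$ are within $o(1)$ of a fixed orthonormal pair. These two functions are therefore bi-Lipschitz coordinates on each plane section of $q'$ parallel to $b_+$ and $b_-$. So the set where both $\mu_\gamma$ and $\mu_{\gamma'}$ are $O(\delta)$ has volume
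$$\lesssim\frac{\rho^{2-d}\delta^2}{|b_+||b_-|}\lesssim\rho\delta^2|q| .$$

Fix a large constant $C'$. Let $n_1(k)$ count the good $\gamma$ with $|\mu_\gamma(k)|\le C'\delta$. Let $n_2(k)$ count the eigenvalues of the remaining blocks of $F^\circ(k)$ in $[-C'\delta,C'\delta]$. Using $|S|\lesssim\rho^{d-1}$, Step 1 and (18),
$$\sum_q\int_{q'}\big(n_1(n_1-1)+n_2\big)\,dk\lesssim\delta^2\rho^{2d-2}+\varepsilon\delta\rho^{d-2}\lesssim\varepsilon\delta\rho^{d-2}.\tag{20}$$

**Step 4: most rays meet the surface.** Each $\xi\in S_\rho$ lies in a unique set $q+\gamma$, and $\gamma\in S$ by (5). Each such set meets $S_\rho$ in area $O(\rho|q|)$. By (18), $\gamma$ is good outside a subset of $S_\rho$ of area $O(\varepsilon\rho^{d-1})$.

Suppose $\gamma$ is good, and identify $q'+\gamma$ with $q'$. By (19), the ray through $\xi$ contains a segment $I_\xi\subset q'+\gamma$ on which $\mu_\gamma$ increases from $-\delta$ to $\delta$. This segment has length $\asymp\delta/\rho$ and lies within $O(\rho^{-5/3})$ of $\xi$.

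Discard $\xi$ if another block of $F^\circ$ has an eigenvalue in $[-\delta,\delta]$ at some point of $I_\xi$. Along $I_\xi$ the matrix $F^\circ$ varies by $O(\delta)$. So for discarded $\xi$, and $C'$ large, we have $n_1(n_1-1)+n_2\ge1$ on all of $I_\xi$. By (20) and polar coordinates, the discarded points have area $O(\varepsilon\rho^{d-1})$.

For every remaining $\xi$, the other blocks have inverses of norm at most $1/\delta$ on $I_\xi$. The numbers of negative eigenvalues of $F^\circ$ at the two endpoints of $I_\xi$ differ by one. By (17) the same holds for $F$. Hence $F$ is singular at some point $\xi^*\in I_\xi$.

If $Fx=0$ there, (17) shows that the part of $x$ orthogonal to $\mathbf e_\gamma$ has norm $O(\varepsilon)\|x\|$. So the kernel is one-dimensional. By (19), a unit eigenvector $\varphi$ of $H(k)$, where $k=\xi^*-\gamma$, is within $O(\varepsilon)$ of $\mathbf e_\gamma$.

This simple eigenvalue is analytic near $k$. Since $\sum_{\gamma'}|k+\gamma'|^2|\varphi(\gamma')|^2\lesssim\rho^2$, its gradient is
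$$2\sum_{\gamma'}(k+\gamma')|\varphi(\gamma')|^2=2\xi^*+O(\varepsilon\rho)\ne0 .$$
So the isoenergetic surface is smooth at $k$.

Radial projection onto $S_\rho$ has Lipschitz constant $1+O(\rho^{-2})$ on the set of all the points $\xi^*$. That set therefore has area at least $(1-C\varepsilon)|S_\rho|$. It maps injectively into $\mathbb T$, because a one-dimensional eigenspace cannot be concentrated at two different lattice sites. The quotient map is a local isometry, so the image has the same area. ∎
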